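# The corona theorem on arbitrary Jordan curves, and a plane domain where it fails

Claude

*Autonomous unpublished manuscript*

## 1. Known results and new results

The *corona theorem holds* on a domain $\Omega\subset\hat{\mathbb C}$ if, for every bounded holomorphic $f:\Omega\to\mathbb C^n$ with $\inf|f|>0$, there is a bounded holomorphic $g$ with $f\cdot g=\sum f_\nu g_\nu=1$.

The source paper, by NewDelman, proves this for $\Omega=\hat{\mathbb C}\setminus E$ when $E$ is a closed subset of a Lipschitz graph and is *homogeneous*:
$$\operatorname{length}(E\cap B(z,r))\ge\epsilon_0r\qquad(z\in E,\ r>0).\tag{1}$$
It also reports an unpublished proof by Jones. The best other results I know, cited from memory, are the following.

* The theorem holds on the disc (Carleson, 1962), on homogeneous Denjoy domains (Carleson, 1983), under conditions on the critical points of Green's function (Jones–Marshall, 1985), and off certain square Cantor sets (Handy, 2009).
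* No thickness is needed if $E$ lies on a line (Garnett–Jones, 1985), a $C^{1+\alpha}$ curve (Moore, 1987), or certain smooth quasicircles (Enríquez-Salamanca and González).
* The theorem fails on some Riemann surfaces of infinite genus (Cole; later Nakai and Barrett–Diller). To my knowledge, whether it holds on every plane domain has remained open.

We remove every geometric assumption on the curve from NewDelman's theorem, and require thickness from one side only. We then show that thickness cannot also be removed.

Let $\Gamma\subset\hat{\mathbb C}$ be a Jordan curve, $D$ one of its complementary domains, and $\omega$ harmonic measure in $D$. Let $E\subsetneq\Gamma$ be closed, with more than one point. The components of $\Gamma\setminus E$ are the *gaps*. Call $E$ **$\epsilon$-thick from $D$** if
$$\omega(z,E)\ge\epsilon\quad\text{whenever }\omega(z,I)=\tfrac12\text{ for some gap }I.$$

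**Theorem A.** *Let $\Gamma$ be any Jordan curve, and let $E\subset\Gamma$ be $\epsilon$-thick from one side. If $f:\hat{\mathbb C}\setminus E\to\mathbb C^n$ is holomorphic and $0<\delta\le|f|\le1$, then $f\cdot g=1$ has a holomorphic solution with $|g|\le C(\epsilon,\delta)$. The constant is independent of $\Gamma$ and $n$.*

**Corollary.** *The corona theorem holds off every closed set satisfying (1) on a chord-arc curve through $\infty$. This includes NewDelman's theorem.*

**Theorem B.** *The corona theorem is false for plane domains. There are a continuous, locally piecewise linear $\mathcal A:\mathbb R\to\mathbb R$, with $\mathcal A'\in L^p$ for all $1\le p<\infty$, and a locally finite union $E$ of disjoint segments of its graph, such that the corona theorem fails on $\mathbb C\setminus E$ for two functions.*

The case of non-homogeneous sets on graphs with $\mathcal A'\in L^\infty$ is not settled here.

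## 2. Proof of Theorem A

The exponential weight below, and the idea of correcting alternately on two simply connected domains, come from NewDelman. We put the whole overlap on one side of $\Gamma$ and replace his nonlinear recursion by a linear splitting. Functions in this section may take values in any finite-dimensional Hilbert space.

For each gap $I$, let $w_I$ map $D$ conformally onto $\{0<\operatorname{Im}w<1\}$, with $\operatorname{Im}w_I=1-\omega(\cdot,I)$. The sets $V_I=\{\operatorname{Im}w_I<1/2\}$ are disjoint. On $V=\bigcup V_I$ write $w=w_I$ and $y=\operatorname{Im}w$. Let $D^*$ be the other side of $\Gamma$, and put
$$U=D^*\cup(\Gamma\setminus E)\cup V.$$
Under the Riemann map of $D$, the complement of $U$ corresponds to the closed hyperbolic convex hull of $E$. Hence $U$ is a Jordan domain, and the curves $\{\operatorname{Im}w_I=1/2\}$ are disjoint arcs of $\partial U$. We have $D\cup U=\hat{\mathbb C}\setminus E$ and $D\cap U=V$. The family $\{V_I\}$ is locally finite in both $D$ and $U$.

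**Lemma 1.** *Let $O$ be $D$ or $U$. Let $b$ be bounded, measurable and supported in $\{\tau\le y\le3/8\}$, where $\tau>0$. Then $\bar\partial u=b\,d\bar w$ has a solution on $O$ with $\|u\|_\infty\le C(\tau)\|b\|_\infty$.*

*Proof.* Assume $\|b\|_\infty=1$. Map $O$ onto the upper half-plane, sending a point of $E$ to $\infty$. The maps $w_I^{-1}$ become univalent maps $\psi_I$ of $\{0<y<1/2\}$ into the half-plane. They send one edge of this strip onto pairwise disjoint real intervals, and extend univalently across that edge by reflection.

For $l\in\mathbb Z$, let $J_{I,l}$ be the image of the part $l<\operatorname{Re}w<l+1$ of that edge. On $[l,l+1]\times[\tau,3/8]$, Koebe's theorems give
$$|\psi_I'|\asymp\operatorname{Im}\psi_I\asymp|J_{I,l}|,\qquad \operatorname{dist}(\psi_I,J_{I,l})\lesssim|J_{I,l}|,$$
with constants depending only on $\tau$.

So the transported form $\tilde b\,d\bar z$ has $|\tilde b|\lesssim1/\operatorname{Im}z$, and $\mu=|\tilde b|\,dA$ gives the image of this rectangle mass $\lesssim|J_{I,l}|$. If that image meets the Carleson square over an interval $J$, then $J_{I,l}\subset CJ$. The $J_{I,l}$ are disjoint, so $\mu$ is a Carleson measure of norm at most $C(\tau)$.

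For compactly supported $\tilde b$, use Jones's solution formula (Acta Math. 150, 1983):
$$u(z)=\frac1\pi\int\frac{(\zeta-\bar\zeta)\,e^{\Theta_\zeta(\zeta)-\Theta_\zeta(z)}}{(z-\zeta)(z-\bar\zeta)}\,\tilde b(\zeta)\,dA(\zeta),\qquad \Theta_\zeta(z)=\int_{\operatorname{Im}\xi\le\operatorname{Im}\zeta}\frac{i\,d\mu(\xi)}{z-\bar\xi}.$$
Here $\operatorname{Re}\Theta_\zeta(z)\ge0$, and $\operatorname{Re}\Theta_\zeta(\zeta)\le C$ by the Carleson condition. The part $|\zeta-z|<\operatorname{Im}z/2$ is bounded by the pointwise estimate on $\tilde b$. With $d\nu=\operatorname{Im}\xi\,|z-\bar\xi|^{-2}d\mu(\xi)$, the rest is at most
$$C\int e^{-\nu\{\operatorname{Im}\xi\le\operatorname{Im}\zeta\}}\,d\nu(\zeta)\le C.$$
Truncation and a weak-* limit give the general case. ∎

**Lemma 2.** *Every $F\in H^\infty(V)$ equals $F^D+F^U$ on $V$, where $F^D\in H^\infty(D)$ and $F^U\in H^\infty(U)$ have norms at most $C(\epsilon)\|F\|_\infty$.*

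*Proof.* Assume $\|F\|_\infty=1$ and put $\tau=\epsilon/9\le1/18$. Take $H$ holomorphic on $D$ with $\operatorname{Re}H=\omega(\cdot,E)$. Then $\operatorname{Re}H\le y$ on $V$. Thickness and Harnack's inequality give $\operatorname{Re}H\ge3\tau$ where $1/4\le y<1/2$.

Let $\chi_1(y)$ be a smooth cutoff equal to $1$ for $y\le1/4$ and $0$ for $y\ge3/8$, extended by zero to $D$. For $\lambda>0$, solve $\bar\partial u_1=e^{-\lambda H}F\,\bar\partial\chi_1$ on $D$ with $|u_1|\le Ce^{-3\lambda\tau}$. Then $F_1=\chi_1F-e^{\lambda H}u_1$ is holomorphic on $D$, and
$$|F_1|\le1+Ce^\lambda,\qquad |F-F_1|\le Ce^{-\lambda\tau}\ \text{ where }y\le2\tau.$$

Let $\chi_2(y)$ be a smooth cutoff equal to $0$ for $y\le\tau$ and $1$ for $y\ge2\tau$, extended by zero to $U$. Solve $\bar\partial u_2=(F-F_1)\bar\partial\chi_2$ on $U$ with $|u_2|\le C(\tau)e^{-\lambda\tau}$. Then $F_2=\chi_2(F-F_1)-u_2$ is bounded and holomorphic on $U$. On $V$,
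$$|F-F_1-F_2|=|(1-\chi_2)(F-F_1)+u_2|\le C(\tau)e^{-\lambda\tau}.$$
Fix $\lambda=\lambda(\epsilon)$ making this at most $1/2$. Repeat with the remainder and sum the geometric series. ∎

*Proof of Theorem A.* The disc corona theorem holds with a bound $C(\delta)$ independent of $n$ (Carleson; Rosenblum and Tolokonnikov). It gives solutions $g^D$ on $D$ and $g^U$ on $U$. On $V$, the antisymmetric matrix $A_{ik}=g_i^Dg_k^U-g_i^Ug_k^D$ satisfies $Af=g^D-g^U$.

Split $A=A^D+A^U$ by Lemma 2, in the space of antisymmetric matrices. Then $g^D-A^Df$ and $g^U+A^Uf$ agree on $V$ and define a bounded holomorphic $g$. Antisymmetry gives $f\cdot g=1$. ∎

*Proof of the Corollary.* If $E=\Gamma$, use Carleson's theorem. Otherwise let $\Phi$ map the upper half-plane onto $D$, fixing $\infty$, and put $X=\Phi^{-1}(E)$. By Lavrentiev's theorem, $|\Phi'|\,dx$ is an $A_\infty$ weight, hence doubling.

Let $J$ be an interval centred at $x\in X$, and let $L$ be the length of $\Phi(J)$. Doubling and the chord-arc condition give $\Gamma\cap B(\Phi(x),cL)\subset\Phi(J)$. By (1) and $A_\infty$, we get $|X\cap J|\ge c'|J|$.

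A point $z$ on the geodesic over a gap of $X$ lies within $\sqrt2\operatorname{Im}z$ of an endpoint $x$ of that gap. Taking $|J|=\operatorname{Im}z$ shows that $X$ has harmonic measure at least $c''>0$ at $z$. So Theorem A applies. ∎

## 3. Obstructions

We turn to Theorem B. Inequalities, products and quotients of pairs are componentwise, and $\|\cdot\|$ is the maximum norm. Write $\mathbb N=\{1,2,\dots\}$ and $\mathbb N_0=\mathbb N\cup\{0\}$. For a pair $P$ and a scalar $A$, put
$$P^m=P_1^{m_1}P_2^{m_2}\ \text{ (a scalar)},\qquad A^{[s]}=(A^{s_1},A^{s_2})\ \text{ (a pair)}.$$
A *coordinate* is a function $\zeta=(z-z_0)/t$ with $t>0$. For functions or 1-forms, "$u\approx_\varepsilon v$ on $K$" means that $u/v$ extends holomorphically near $K$ and $|u/v-1|<\varepsilon$ on $K$.

Let $a=(\alpha,\beta)=(1/16,1/2)$ and $Z=\{p:\|1/p-a\|\le1/32\}$. This set is compact, and
$$10<|p_1|\le32,\qquad1<|p_2|<3\qquad(p\in Z).\tag{2}$$
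A pair $P$ of nonconstant polynomials is *admissible* if $P(\mathbb C)\cap Z=\emptyset$. Let $\Omega_P$ be the component of $\{|P_1|>1,\ |P_2|>1\}$ containing $\infty$. On $\Omega_P$, the pair $f=1/P-a$ satisfies $1/32<\|f\|\le2$.

Fix $M\ge1$. Let $\mathcal S(P)$ be the set of holomorphic $g$ on $\Omega_P$ with $f\cdot g=1$ and $\|g\|\le M$.

**Proposition 3.** *There is an admissible $P$ with $\mathcal S(P)=\emptyset$.*

Call $(P,h)$ an **obstruction** if $P$ is admissible, $h\not\equiv0$ is rational, and
$$J(g):=\operatorname{Re}\frac1{2\pi i}\oint\frac{g_2}{f_1}\,h\,dz>0\qquad\text{for all }g\in\mathcal S(P).$$
The integral is over a large circle. If $h=O(z^{-2})$, it vanishes, so $\mathcal S(P)$ must be empty.

An obstruction is *polynomial* if $h$ is a polynomial. In that case we always write
$$j=(\deg P_1,\deg P_2),\qquad k=1+\deg h.$$
The plan is to make $j/k$ large and then remove the pole of $h\,dz$ at $\infty$. We start with a residue computation in the spirit of Cole's example.

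**Lemma 4.** *If $N\ge3$ and $2^N>2M$, then $P=(z^N,z^{N+1})$ and $h=z^{k-1}$, with $k=N^2-N-1$, form an obstruction.*

*Proof.* Admissibility follows from (2), and $\Omega_P=\{|z|>1\}$. Shrink the contour towards $|z|=1$, where it contributes at most $M/(1-\alpha)<2M$ in modulus. At the roots of $z^N=1/\alpha$ we have $g_2=1/(z^{-N-1}-\beta)$. So the residues sum to
$$\frac1{N\alpha}\sum_{z^N=1/\alpha}\frac{z^k}{\beta-z^{-N-1}}=\sum_{b\ge0}\frac{\beta^{-b-1}}{N\alpha}\sum_{z^N=1/\alpha}z^{k-b(N+1)}.$$
Every inner sum is nonnegative. The term $b=N-1$ equals $\beta^{-N}=2^N$. ∎

The next lemma passes from one obstruction to another that contains approximate copies of it.

**Lemma 5.** *Let $(P,h)$ be a polynomial obstruction. Fix $\rho$ with $|P_1|,|P_2|\ge64$ for $|z|\ge\rho$. There are $\rho_1>\rho$ and $0<\eta<1/2$ with the following property.*

*Let $\tilde P$ be admissible and $\tilde h$ rational. Suppose there are finitely many coordinates $\zeta_i$, weights $c_i>0$ with $\sum c_i=1$, and smooth closed Jordan regions $\Delta\subset\mathbb C$ such that:*

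* **(a)** *$\tilde P\approx_\eta P(\zeta_i)$ and $\tilde h\,dz\approx_\eta c_ih(\zeta_i)\,d\zeta_i$ on $\{|\zeta_i|\le\rho_1\}$.*
* **(b)** *The regions $\Delta$ and the discs $\{|\zeta_i|\le\rho\}$ are pairwise disjoint. Their interiors contain all zeros of $\tilde P_1\tilde P_2$ and all finite poles of $\tilde h$.*
* **(c)** *$|\tilde P_1|,|\tilde P_2|\ge32$ on each $\partial\Delta$, and $\sum_\Delta\int_{\partial\Delta}|\tilde h|\,|dz|<\eta$.*

*Then $(\tilde P,\tilde h)$ is an obstruction.*

We call $\int_{\partial\Delta}|\tilde h|\,|dz|$ the *cost* of $\Delta$.

*Proof.* By the maximum principle for $1/\tilde P_\nu$, we have $|\tilde P_\nu|\ge32$ on the closed common exterior of the regions and discs. This connected set therefore lies in $\Omega_{\tilde P}$, and $|\tilde g_2/\tilde f_1|\le32M$ on it for $\tilde g\in\mathcal S(\tilde P)$. If $J(\tilde g)\le0$, Cauchy's theorem and $\sum c_i=1$ give an index $i$ with
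$$\operatorname{Re}\frac1{2\pi i}\oint_{|\zeta_i|=\rho}\frac{\tilde g_2}{\tilde f_1}\,\frac{\tilde h\,dz}{c_i}\le6M\eta.\tag{3}$$

Suppose the lemma fails along a sequence $\rho_1\to\infty$, $\eta\to0$. View each offending $\tilde g$ in the coordinate $\zeta_i$ given by (3). By (a), every compact connected subset of $\Omega_P\setminus\{\infty\}$ containing $\{|\zeta|=\rho\}$ eventually lies in the domain of $\tilde g$. A subsequence converges, and the limit extends over $\infty$ to some $g\in\mathcal S(P)$. By (a) and (3), $J(g)\le0$, a contradiction. ∎

## 4. Two operations on obstructions

The first operation adds one distant zero.

**Lemma 6.** *Let $(P,h)$ be a polynomial obstruction. Let $s\in\mathbb N^2$ be not parallel to $j$, let $r\in\mathbb N_0$, and suppose $s/(r+1)<j/k$. For large $R$,*
$$\tilde P=P\,(1-z/R)^{[s]},\qquad\tilde h=h\,(1-z/R)^r$$
*form an obstruction. Its degree data are $j+s$ and $k+r$.*

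*Proof.* Suppose $\tilde P(z_R)\in Z$ along a sequence $R\to\infty$. A bounded subsequence of $z_R$ would contradict the admissibility of $P$. If $z_R\to\infty$, then
$$j\log|z_R|+s\log|1-z_R/R|=O(1),$$
contradicting the independence of $j$ and $s$. So $\tilde P$ is admissible for large $R$.

Put $\mu=\min_\nu j_\nu/s_\nu$ and $\Delta=\{|1-z/R|\le C_0R^{-\mu}\}$. For a large fixed $C_0$, we have $|\tilde P_\nu|\ge32$ on $\partial\Delta$. The cost is $O(R^{k-(r+1)\mu})$, which tends to $0$. Apply Lemma 5 with the single coordinate $z$. ∎

The second operation needs two preparations. The first is a quantitative form of the unboundedness of the Cauchy transform on $L^1$.

**Lemma 7.** *Let $q\not\equiv0$ be a polynomial and let $R,\varepsilon>0$. There are finitely many coordinates $\zeta_i$ with disjoint discs $\{|\zeta_i|\le R\}$, weights $c_i>0$ with $\sum c_i=1$, and a rational function $\theta$ with simple poles, such that*
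$$\theta\,dz\approx_\varepsilon c_i\,q(\zeta_i)\,d\zeta_i\ \text{ on }\{|\zeta_i|\le R\},\qquad\sum_p|\operatorname{res}_p\theta|<\varepsilon,$$
*and $\theta$ has a zero of order exactly two at $\infty$.*

*Proof.* Let $Q'=q$ and $b=\deg Q$. For large $T>0$, the function $\theta_1=q/(1-Q/T)$ satisfies $\theta_1\approx_\varepsilon q$ on $\{|z|\le R\}$. It has $b$ simple poles, each with residue $-T$, and $\theta_1\sim-bT/z$ at $\infty$.

We construct $\theta_L$ inductively with these properties:

* its poles are simple, and $\sum|\operatorname{res}\theta_L|<2bT$;
* $\theta_L\sim-bT/z$ at $\infty$;
* the required approximations hold on disjoint discs of total weight $L$.

Given $\theta_L$, put $\Xi(\xi)=-\xi\theta_L(\xi)/(bT)$, so that $\Xi(\infty)=1$. Define
$$\theta_{L+1}(z)=\theta_1(z)\prod_{p:\,Q(p)=T}\Xi\Big(\frac{z-p}t\Big).$$
As $t\to0$, the product tends to $1$ uniformly on $\{|z|\le R\}$. In each coordinate $\xi=(z-p)/t$,
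$$\theta_{L+1}\,dz=(1+o(1))\,b^{-1}\theta_L(\xi)\,d\xi,$$
where the factor $1+o(1)$ is holomorphic and converges uniformly on bounded sets.

The poles of $\theta_{L+1}$ are the $b$ copies of the poles of $\theta_L$, and their total absolute residue tends to that of $\theta_L$. Use the disc $\{|z|\le R\}$ with weight $1$, together with the $b$ copies of each old disc, with weights divided by $b$. The total weight is $L+1$, and all strict inequalities persist for small $t$.

Finally take $L>3bT/\varepsilon$ and set $\theta=\theta_L/\big(L(1-z/R')\big)$ with $R'$ large. The residue at the new pole tends to $bT/L$ as $R'\to\infty$. Divide the weights by $L$. ∎

The second preparation is Hilbert's lemniscate theorem with a length bound.

**Lemma 8.** *Given finitely many disjoint discs $K_i=\{|\zeta_i|\le2R\}$, there is a nonconstant polynomial $\Pi$ such that:*

* *$|\Pi|<1$ on each $\{|\zeta_i|\le R\}$, and $|\Pi|>1$ outside $\bigcup\operatorname{int}K_i$;*
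* *$\Pi'\ne0$ on $\{|\Pi|=1\}$, and the part of this curve in $K_i$ has $\zeta_i$-length at most $7R$.*

*Proof.* Let $G$ be Green's function, with pole at $\infty$, of the complement of $K=\bigcup\{|\zeta_i|\le R\}$. It extends harmonically across the boundary circles with nonzero gradient. So for small $\gamma$ it has no critical points in $\{0<G\le2\gamma\}\subset\bigcup\operatorname{int}K_i$, and $\{G=\gamma\}$ is $C^1$-close to those circles.

The monic Fekete polynomials $F_b$ of $K$ have their zeros in $K$ and satisfy $b^{-1}\log|F_b|\to G+\log\operatorname{cap}K$ locally uniformly off $K$ (see Ransford, *Potential Theory in the Complex Plane*, §5.5). These functions are harmonic, so their derivatives converge too.

Take $\Pi=F_b/(e^\gamma\operatorname{cap}K)^b$ with $b$ large. By the maximum principle, $|\Pi|<1$ inside $\{G=\gamma/2\}$ and $|\Pi|>1$ outside $\{G=2\gamma\}$. In between, $\{|\Pi|=1\}$ converges in $C^1$ to $\{G=\gamma\}$. ∎

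**Lemma 9.** *Let $(P,h)$ be a polynomial obstruction, and let $m\in\mathbb N_0^2$ satisfy $P^m\mid h$. Let $s,s'\in\mathbb N^2$ be linearly independent, with neither parallel to $j$. Put $d=s+s'$. Assume $d_2\ge d_1$ and, for both $\sigma\in\{s,s'\}$,*
$$k\,\sigma<(m\cdot\sigma+1)\,j,\tag{4}$$
$$(m\cdot d)\,\sigma<(m\cdot\sigma+1)\,d.\tag{5}$$
*Then there is an obstruction $(\tilde P,\tilde h)$ with $\tilde h=\theta\tilde P^m$, where $\theta$ is rational with a zero of order exactly two at $\infty$. The direction of $\deg\tilde P$ can be taken arbitrarily close to that of $d$.*

*Moreover, $\tilde h/\tilde P^{m'}$ is a polynomial whenever $m'\in\mathbb N_0^2$ satisfies $P^{m'}\mid h$ and $m'\cdot\sigma<m\cdot\sigma$ for both $\sigma$.*

*Proof.* Take $\rho,\rho_1,\eta$ from Lemma 5. We choose a large $R>\rho_1$, **then** a small $\varepsilon<1/4$, **then** a large $n$. Except in Step 3, constants depend only on $P,h,m,s,s'$.

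**Construction.** Apply Lemma 7 to $q=h/P^m$ with radius $2R$. This gives $\theta$, weights $c_i$, and discs $K_i=\{|\zeta_i|\le2R\}$. Choose a small closed disc $K_p$ about each pole $p$ of $\theta$, with all discs disjoint. Put
$$P^*=\prod_iP(\zeta_i)\prod_p(z-p)^{[d]}.$$
Define $F=P(\zeta_i)/P^*$ near $K_i$ and $F=(z-p)^{[d]}/P^*$ near $K_p$. Both components of $F$ are holomorphic and zero-free there. Since $s,s'$ are independent, we can write $\log F=\varphi s+\psi s'$ with holomorphic scalars $\varphi,\psi$.

By Runge's theorem, approximate $e^\varphi,e^\psi$ by polynomials $A,B$ so closely that $P^\circ=P^*A^{[s]}B^{[s']}$ satisfies
$$P^\circ\approx_\varepsilon P(\zeta_i)\ \text{ on }K_i,\qquad P^\circ\approx_\varepsilon(z-p)^{[d]}\ \text{ on }K_p.$$
The zeros of $AB$ lie outside all these discs. After adding small constants to $A$ and $B$, they are simple. With $\Pi$ from Lemma 8, set
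$$\tilde P=P^\circ\,(1-\Pi^n)^{[s]}(1+\Pi^n)^{[s']},\qquad\tilde h=\theta\tilde P^m.$$
Then $\deg\tilde P=\deg P^\circ+n(\deg\Pi)d$, whose direction tends to that of $d$. We now check admissibility and the hypotheses of Lemma 5.

**Step 1: the discs $|\zeta_i|\le R$.** Here $\Pi^n\to0$ uniformly, so (a) holds for small $\varepsilon$ and large $n$. The closed set $P(\mathbb C)$ misses the compact set $Z$. Hence $\tilde P$ also avoids $Z$ here, for small $\varepsilon$ and large $n$.

**Step 2: the annuli $R\le|\zeta_i|\le2R$.** Here
$$|P^\circ_\nu|\asymp R^{j_\nu},\qquad|\theta\,(P^\circ)^m|\,|dz|\le Cc_iR^{k-1}|d\zeta_i|.\tag{6}$$
If $\tilde P(z)\in Z$ and $u=\Pi(z)^n$, then
$$j\log R+s\log|1-u|+s'\log|1+u|=O(1).$$
For large $R$, one of $|1\mp u|$ is below $1$, so the other lies in $[1,3]$. Thus $j\log R$ is within bounded distance of $\mathbb Rs$ or $\mathbb Rs'$. This is impossible for large $R$.

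To enclose the zeros of $1-\Pi^n$, put $\mu=\min_\nu j_\nu/s_\nu$ and $\varrho=C_0R^{-\mu}$. Take as regions the components of $\{|1-\Pi^n|\le\varrho\}$. Fix $C_0$ so large that (6) gives $|\tilde P_\nu|\ge32$ on their boundaries, and take $R$ so large that $\varrho<1/2$.

For large $n$, these components lie in the open annuli, within $O(1/n)$ of the lemniscate. Each is mapped conformally onto a disc by $\Pi^n$. The component about a solution $z_0$ of $\Pi^n=1$ has perimeter at most $(4\pi+o(1))\varrho/(n|\Pi'(z_0)|)$. The lemniscate arc from $z_0$ to the next solution has length $(2\pi+o(1))/(n|\Pi'(z_0)|)$. So the perimeters in $K_i$ have total $\zeta_i$-length at most $21\varrho R$.

By (6), the total cost is at most
$$C\sum_ic_i\,R^k\varrho^{\,m\cdot s+1}\le C'R^{\,k-(m\cdot s+1)\mu}.$$
The exponent is negative by (4). Treat $1+\Pi^n$ in the same way, using $s'$. Fix $R$ so that the two families together cost less than $\eta/3$. **This choice is independent of $\varepsilon$ and of the number of discs.**

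**Step 3: the exterior, away from the poles of $\theta$.** Constants in this step may depend on everything except $n$. Outside $\bigcup\operatorname{int}K_i$ we have $\inf|\Pi|>1$, so uniformly there
$$|\tilde P_\nu|=(1+o(1))\,|P_\nu^\circ|\,|\Pi|^{nd_\nu}.\tag{7}$$
Hence, for large $n$, $\tilde P$ avoids $Z$ outside fixed small neighbourhoods of the zeros of $AB$ and the poles of $\theta$.

Let $z_0$ be a zero of $A$ or $B$, and put $\sigma=s$ or $s'$ respectively. Near $z_0$,
$$|\tilde P_\nu|\asymp|z-z_0|^{\sigma_\nu}|\Pi|^{nd_\nu}.$$
Since $\sigma$ and $d$ are independent, $\tilde P(z)\in Z$ would bound $n\log|\Pi(z)|$. This is impossible for large $n$.

Put $\Lambda=|\Pi(z_0)|^n$ and $\mu'=\min_\nu d_\nu/\sigma_\nu$. Enclose $z_0$ in the disc of radius $C_1\Lambda^{-\mu'}$. This radius is exponentially small in $n$, so $|\Pi|^n=(1+o(1))\Lambda$ on the disc. For large $C_1$, we get $|\tilde P_\nu|\ge32$ on its boundary. Its cost is $O(\Lambda^{m\cdot d-(m\cdot\sigma+1)\mu'})$, which tends to $0$ by (5). The number of these discs is independent of $n$, so together they eventually cost less than $\eta/3$.

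**Step 4: the poles of $\theta$.** On $K_p$ put $v=(z-p)\Pi(z)^n$. By (7), for large $n$,
$$\tfrac12|v|^{d_\nu}\le|\tilde P_\nu|\le\tfrac32|v|^{d_\nu}.$$
Since $d_2\ge d_1$, the inequality $|\tilde P_1|>10$ implies $|\tilde P_2|>3$. By (2), $\tilde P$ avoids $Z$ here.

Enclose $p$ in the disc of radius $100|\Pi(p)|^{-n}$. On its boundary $|v|\to100$, so $32\le|\tilde P_\nu|\le C$. For large $n$ its cost is at most $C|\operatorname{res}_p\theta|$. These costs total at most $C\varepsilon$, which is below $\eta/3$ for small $\varepsilon$.

**Conclusion.** For large $n$ the regions are disjoint, and (b) holds by construction. By Lemma 5, $(\tilde P,\tilde h)$ is an obstruction.

It remains to consider $\tilde h/\tilde P^{m'}=\theta\tilde P^{m-m'}$. On $\{|\zeta_i|\le R\}$ it is a holomorphic multiple of $(h/P^{m'})(\zeta_i)$. At the zeros in Steps 2 and 3 its order is at least $(m-m')\cdot\sigma>0$. At each $p$ its order is $(m-m')\cdot d-1\ge0$. It has no finite poles, so it is a polynomial. ∎

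## 5. Proof of Proposition 3

Call $x\in(0,\infty)^2$ *attained* if some polynomial obstruction satisfies
$$j/k>x,\qquad P^m\mid h\ \text{ for all }m\in\mathbb N_0^2\text{ with }m\cdot x\le1.$$

For the obstruction in Lemma 4, choose $x^0$ with $j/(k+1)<x^0<j/k$ and with $x^0_2/x^0_1>1$ irrational. If $m\cdot x^0\le1$, then $m\cdot j\le k$. Equality would force $m_2\equiv-1\pmod N$, and hence $m\cdot j\ge N^2-1>k$. So $m\cdot j\le k-1$ and $P^m\mid h$. Thus $x^0$ is attained.

**Claim.** *The number $t^*=\sup\{t:tx^0\text{ is attained}\}$ is infinite.*

Suppose not, and put $x=t^*x^0$. Then:

$(*)$ For every $x'<x$, some polynomial obstruction has $j/k>x'$ and $P^m\mid h$ whenever $m\cdot x\le1$.

We will construct a polynomial obstruction with
$$j/k>x,\qquad P^{m'}\mid h\ \text{ whenever }m'\in\mathbb N_0^2,\ m'\cdot x<1.\tag{8}$$
Then $tx$ is attained for some $t>1$, which is a contradiction.

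**Case 1: no $m\in\mathbb N_0^2$ has $m\cdot x=1$.** We first find $s\in\mathbb N^2$ and arbitrarily large $r\in\mathbb N$ with
$$rx<s<(r+1)x.\tag{9}$$
Let $\mathcal L=\{m\in\mathbb Z^2:m\cdot x\in\mathbb Z\}$. By Kronecker's theorem, the vectors $s-rx$, with $s\in\mathbb Z^2$ and $r$ arbitrarily large, approximate every $y$ such that $m\cdot y\in\mathbb Z$ for all $m\in\mathcal L$. So we need such a $y$ with $0<y<x$.

Since $x_2/x_1$ is irrational, $\mathcal L$ has rank at most one. If $\mathcal L=0$, any $y$ works. Otherwise $\mathcal L=\mathbb Zm$ with $l=m\cdot x\ge1$. If $l\ge2$, take $y=x/l$. If $l=1$, the entries of $m$ have opposite signs, and we take a small $y>0$ with $m\cdot y=0$. This proves (9).

The directions of these $s$ tend to the irrational direction of $x$. So we can fix two solutions of (9) with nonparallel $s$. By $(*)$, choose an obstruction with $j/k>s/(r+1)$ for both. Keep a solution whose $s$ is not parallel to $j$.

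Apply Lemma 6 repeatedly with this $(s,r)$. Its hypotheses persist, and
$$\frac{j+ns}{k+nr}\longrightarrow\frac sr>x.$$
If $m'\cdot x<1$, then (9) gives $m'\cdot s<r+1$, so $m'\cdot s\le r$. Thus the divisibilities persist too, and we obtain (8).

**Case 2: $m\cdot x=1$ for some $m\in\mathbb N_0^2$.** Put $\ell(v)=v_1x_2-v_2x_1$. Then
$$v=(m\cdot v)x+\ell(v)(m_2,-m_1).$$
With $\gamma=\min(x_1,x_2)/(3\max(m_1,m_2))$, it follows that
$$|v_\nu-(m\cdot v)x_\nu|\le\frac{|\ell(v)|}{3\gamma}\,x_\nu.\tag{10}$$

By irrationality, infinitely many $\sigma\in\mathbb N^2$ have $0<\ell(\sigma)<\gamma$, and infinitely many have $-\gamma<\ell(\sigma)<0$. Their directions tend to that of $x$. Fix two nonparallel vectors of each kind, so long that $\sigma_2>\sigma_1$ and $m'\cdot\sigma<m\cdot\sigma$ for the finitely many $m'$ in (8). By (10), each satisfies
$$\frac{\sigma}{m\cdot\sigma+1}<\Big(1-\frac2{3(m\cdot\sigma+1)}\Big)x.\tag{11}$$

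By $(*)$, choose an obstruction satisfying (4) for all four vectors. It has $P^m\mid h$. Select $s,s'$ among the four, neither parallel to $j$, with $\ell(s)>0>\ell(s')$. Put $d=s+s'$. Then $|\ell(d)|<\gamma$, and $m\cdot\sigma+1\le m\cdot d$ for $\sigma=s,s'$. So (10) and (11) give, for $v\in\mathbb N^2$,
$$\frac{|\ell(v)|}{m\cdot v}<\frac\gamma{m\cdot d}\quad\Longrightarrow\quad\frac\sigma{m\cdot\sigma+1}<\frac v{m\cdot v}\quad(\sigma=s,s').\tag{12}$$
Taking $v=d$ proves (5).

Lemma 9 now gives a new obstruction with all the divisibilities in (8). It is polynomial, by the case $m'=0$. Its degree data, again written $j,k$, satisfy $k=m\cdot j-1$. We take the direction of $j$ so close to that of $d$ that $v=j$ satisfies the hypothesis of (12).

If $|\ell(j)|\ge\gamma$, choose $\sigma\in\{s,s'\}$ with $\ell(\sigma)$ opposite in sign to $\ell(j)$. Then $\sigma$ is not parallel to $j$. By (12), Lemma 6 applies with this $\sigma$ and $r=m\cdot\sigma$. It decreases $|\ell(j)|$ by $|\ell(\sigma)|$. It preserves the hypothesis of (12), the relation $k=m\cdot j-1$, and the divisibilities.

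After finitely many such steps, $|\ell(j)|<\gamma$. Then (10) gives $j>(m\cdot j-\tfrac13)x>kx$. This proves (8), and hence the Claim.

**End of the proof.** By the Claim, some polynomial obstruction has $j_1,j_2>3k$. Choose $s,s'$ among $(1,1),(1,2),(1,3)$, distinct and not parallel to $j$. Conditions (4) and (5) hold with $m=0$. Lemma 9 gives an obstruction $(\tilde P,\theta)$ with $\theta=O(z^{-2})$. Therefore $\mathcal S(\tilde P)=\emptyset$. ∎

## 6. Proof of Theorem B

Gamelin (1970) showed that unbounded corona constants for finitely connected plane domains yield a plane domain where the theorem fails. We give a direct argument that also puts the boundary on a graph.

Call $(K,u)$ *$M$-bad* if $K$ is a finite union of disjoint segments, $u:\hat{\mathbb C}\setminus K\to\mathbb C^2$ is holomorphic,
$$u(\infty)=0,\qquad\|u\|\le2,\qquad\|u-a\|\ge1/40,$$
and $(u-a)\cdot g=1$ has no holomorphic solution with $\|g\|\le M$.

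Take $P$ from Proposition 3. Each complementary component of $\Omega_P$ contains a component of $\{|P_1|\le1\}$ or $\{|P_2|\le1\}$. So there are finitely many, and none is a point. By the parallel slit theorem, a conformal map fixing $\infty$ takes $\Omega_P$ onto the complement of finitely many vertical segments $S_l$. Transporting $1/P$ gives an $M$-bad pair with $\|u\|\le1$ and $\|u-a\|>1/32$.

**Tilting the slits.** By Cauchy's formula, $u=\sum u_l$, where $u_l$ is bounded and holomorphic off $S_l$ and vanishes at $\infty$. Choose rigid motions $T_l$ near the identity so that the segments $T_lS_l$ are nonvertical and have disjoint projections on $\mathbb R$. Put $u^T=\sum u_l\circ T_l^{-1}$.

As the motions tend to the identity, $u^T-u\circ T_l^{-1}\to0$ uniformly near $T_lS_l$, and $u^T\to u$ uniformly away from the slits. So $u^T$ eventually satisfies the required bounds. By Montel's theorem it is eventually $M$-bad.

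Thus for each $n\in\mathbb N$ there is an $n$-bad pair $(K_n,u_n)$ with $K_n$ on the graph of a compactly supported piecewise linear function $\mathcal A_n$. Dilations preserve slopes, so after shrinking we may assume
$$\operatorname{supp}\mathcal A_n\subset[-1,1],\qquad\int\big(e^{|\mathcal A_n'|}-1\big)\,dx<2^{-n}.$$

**Assembling the domain.** By Montel's theorem and removability of $\infty$, there are $R_n>1$ and $\eta_n>0$, with $K_n\subset B(0,R_n)$, such that the following holds. If $v$ is holomorphic on $B(0,R_n)\setminus K_n$ and $\|v-u_n\|\le\eta_n$, then $(v-a)\cdot g=1$ has no holomorphic solution there with $\|g\|\le n$. Enlarge $R_n$ so that also $\|u_n\|<2^{-n}/100$ for $|z|\ge R_n$.

Choose real $z_n\to+\infty$ inductively, so rapidly that the discs $B_n=B(z_n,R_n)$ are disjoint and
$$\|u_l(z-z_l)\|<2^{-l}\eta_n\qquad(z\in B_n,\ l\ne n).$$
This is possible because each $u_l$ vanishes at $\infty$. Set
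$$E=\bigcup_n(z_n+K_n),\qquad\mathcal A(x)=\sum_n\mathcal A_n(x-z_n),\qquad f(z)=\sum_nu_n(z-z_n)-a.$$

Then $E$ lies on the graph of $\mathcal A$, and $\mathcal A'\in L^p$ for all $1\le p<\infty$. At each point of $\mathbb C\setminus E$, all terms of the last series but one have total norm below $1/100$. So $f$ is holomorphic there, with $1/100\le\|f\|\le3$.

Suppose $g$ were a bounded holomorphic solution of $f\cdot g=1$. Take $n\ge\sup\|g\|$. Restricting $g$ to $B_n\setminus E$ contradicts the choice of $R_n$ and $\eta_n$. Hence the corona theorem fails on $\mathbb C\setminus E$. ∎
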